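\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\Call}{\textsc{Call}}
\newcommand{\Load}{\textsc{Load}}

\title{Polynomial Pass Lower Bounds for Approximate Matching\\ in Random-Order Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every constant $\eps>0$, one pass over a random-order stream is now known to suffice for a $(1-\eps)$-approximate maximum matching in semi-streaming space. When $\eps$ is allowed to shrink with $n$, the known algorithms use $\poly(1/\eps)$ passes. Previous lower bounds are at most logarithmic in $1/\eps$, even for adversarial order.

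We show that polynomially many passes are necessary. For $\eps$ between $1/n$ and $1/\polylog(n)$, any algorithm with $n\cdot\poly(1/\eps)\le n^{2-\Omega(1)}$ space needs $\eps^{-\Omega(1)}$ passes, and any algorithm with $n^{2-\Omega(1)}$ space needs $\eps^{-\Omega(1/\log\log n)}$ passes. Both bounds hold for randomized algorithms, for bipartite graphs, for uniformly random arrival order, and even when the algorithm only has to estimate the \emph{size} of the maximum matching.
\end{abstract}

\section{Introduction}

A graph streaming algorithm reads the edges of an $n$-vertex graph in one or more passes and has too little memory to store them. With $O(n\,\polylog(n))$ space it is called a \emph{semi-streaming} algorithm \cite{FKMSZ}. In a \emph{random-order} stream the graph is arbitrary, but its edges are permuted uniformly at random before the first pass.

For maximum matching, the best constant achievable in one pass is now understood. In adversarial order the greedy ratio of $1/2$ is optimal \cite{AJX}. In random order, Bernstein \cite{Ber} achieved $2/3-\eps$ and asked whether $1-\eps$ is possible or whether there is a lower bound. Assadi and Behnezhad \cite{AB} went slightly past $2/3$, and Farhadi, Hajiaghayi and Mahdavi \cite{FHM} recently reached $1-\eps$ for every constant $\eps$.

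What remains is the price of accuracy. A single pass does not suffice for $\eps=\Theta(1/\log n)$ \cite{AB}, and the known multi-pass algorithms take $\poly(1/\eps)$ passes \cite{AG,ALT,Ass}. The known lower bounds are exponentially smaller (Table~\ref{table}). They leave room for an algorithm with $\poly(\log n,\log(1/\eps))$ passes. Such an algorithm looks most plausible if it may assume random order, use far more than linear space, and report only the matching size. We rule it out under all three relaxations at once.

\begin{theorem}[Main result]\label{thm:main}
For every $\delta\in(0,1)$ there is $\kappa>0$ such that the following holds for all sufficiently large even $n$. Let $1/n\le\eps\le(\log n)^{-1/\kappa}$ and $1\le s\le n^{1-\delta}$, and put
\[
L=2+\frac{\log s}{\log(1/\eps)} .
\]
Suppose a randomized algorithm with $ns$ bits of memory distinguishes $n$-vertex bipartite graphs that have a perfect matching from those whose maximum matching has size at most $(1-\eps)n/2$, with probability $2/3$ over its coins and a uniformly random order of the edges. Then it makes at least $\frac12\,\eps^{-\kappa/\log L}$ passes.
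\end{theorem}

If $s=\poly(1/\eps)$, which includes all semi-streaming algorithms, then $L$ is constant and the bound is $\eps^{-\Omega(1)}$. For $s=n^{1-\delta}$ it is still $\eps^{-\Omega(1/\log\log n)}$, and it is $n^{\Omega(1)}$ when $\eps=n^{-\Omega(1)}$. The theorem applies to any algorithm that finds a $(1-\eps/3)$-approximate matching, or that estimates the size of the maximum matching or minimum vertex cover within $1\pm\eps/3$. It also applies to adversarial order.

The exponent $\kappa$ is small, and we do not determine its best value. The theorem also says nothing about constant $\eps$. By \cite{FHM}, some restriction of this kind is unavoidable in random order.

\begin{table}[t]
\centering\small
\begin{tabular}{lllll}
\toprule
 & \textbf{Task} & \textbf{Order} & \textbf{Space} & \textbf{Passes}\\
\midrule
Guruswami, Onak \cite{GO} & exact size & adversarial & $n\,\polylog(n)$ & $\Omega(\log n/\log\log n)$\\
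Chen et al.\ \cite{CKPSSY} & exact size & adversarial & $n^{2-\delta}$ & $\Omega(\sqrt{\log n})$\\
Assadi, Behnezhad \cite{AB} & approx.\ matching & random & $n\,\polylog(n)$ & $\ge2$\\
Assadi, Sundaresan \cite{AS} & approx.\ size & adversarial & $n\,\polylog(n)$ & $\Omega(\log(1/\eps))$\\
Liu et al.\ \cite{LNNS} & approx.\ matching & adversarial & $n\,\polylog(n)$ & $\Omega(\log(1/\eps))$\\
\textbf{This paper} & approx.\ size & random & $n\,\poly(1/\eps)$ & $\eps^{-\Omega(1)}$\\
\textbf{This paper} & approx.\ size & random & $n^{2-\delta}$ & $\eps^{-\Omega(1/\log\log n)}$\\
\bottomrule
\end{tabular}
\caption{Pass lower bounds for matching. The bound of \cite{AB} is for $\eps=\Theta(1/\log n)$. The bound of \cite{AS} assumes that dense Ruzsa--Szemer\'edi graphs exist. The bounds of \cite{AS,LNNS} cover constant $\eps$, while ours need $\eps\le1/\polylog(n)$.}
\label{table}
\end{table}

\paragraph*{Related Work}
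In adversarial order, a $(1-\eps)$-approximate bipartite matching can be found in $O(1/\eps^2)$ passes \cite{ALT}, or in $O(\log(n)/\eps)$ passes with $n\cdot\poly(1/\eps,\log n)$ space \cite{AG,Ass}. So $\eps^{-\Theta(1)}$ is the right answer in the first regime of our theorem. An exact bipartite matching can be found in $n^{3/4+o(1)}$ semi-streaming passes \cite{AJJST}.

The closest earlier lower bounds are those of Assadi and Raz \cite{AR}, Chen et al.\ \cite{CKPSSY}, and Assadi and Sundaresan \cite{AS}. From this line of work we take the idea of surrounding a dense graph by gadgets that secretly select a sparse part of it, and of splitting a secret among several such graphs. In \cite{CKPSSY,AS}, each level of recursion adds one pass. In our construction, each level multiplies the number of passes by a constant.

We also use convexity to keep paths straight, as in Behrend \cite{Beh} and Hesse \cite{Hes}, and we erase intermediate values by recomputing them, as in Bennett \cite{Ben}. Random order is handled with XOR gadgets in the manner of \cite{AB}. The one substantial result we use as a black box is the lifting theorem of Chattopadhyay et al.\ \cite{CFKMP}.

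\paragraph*{Overview of Techniques}
The proof has two parts. The first is a lower bound for algorithms that make rounds of parallel queries. A secret is split among a few large tables, and hidden \emph{keys} say which entries hold it. Keys and table entries are themselves hidden recursively. Until an algorithm has found the keys it must spread its queries over all the entries, so it cannot finish the relevant entries while it is working on the keys. The two running times therefore partly add up. A concave measure of work makes this precise, and $k$ levels force $2^{\Omega(k)}$ rounds.

The second part turns this problem into a layered graph with nearly quadratically many hidden bits. Table entries are drawn along straight lines in a grid. Lines of different directions cross and share vertices, so we must stop paths from changing lines. Counting a path's wrong turns would take, at each level, a counter as large as the length of the graph, for a total blow-up of $2^{\Omega(k^2)}$. Instead we put all the levels in the same grid, at geometrically decreasing scales of time and direction. The test at one scale bounds the deviation that the next scale can see, so each test works modulo a small number. The blow-up is then only $L^{O(k)}$.

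\section{Notation and Preliminaries}

Logarithms are in base two, and $[N]=\{0,\dots,N-1\}$. We write $|\cdot|$ for the Euclidean norm of a vector. Constants may depend on $\delta$, and $n$ is always sufficiently large.

An \emph{$R$-round query algorithm} reads a set of input variables in each of $R$ rounds. Each set may depend on the answers from earlier rounds. Its \emph{view} is the list of queries and answers so far. We need a standard direct product bound (compare \cite{NRS}).

\begin{lemma}\label{lem:product}
Consider $t$ independent random objects, each with its own variables. Let $\mathcal E_i$ be an event determined by object $i$ and the sequence of query sets made to it. If every $R$-round algorithm for object $i$ alone achieves $\mathcal E_i$ with probability at most $\rho$, then every $R$-round algorithm for all the objects achieves $\mathcal E_1\cap\dots\cap\mathcal E_t$ with probability at most $\rho^t$.
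\end{lemma}
\begin{proof}
We may assume the algorithm is deterministic. After each round, let $P_i$ be the largest conditional probability of $\mathcal E_i$ achievable in the remaining rounds, given the view of object $i$. Conditioned on the whole view the objects remain independent, and no choice of queries increases $P_i$ in expectation. So $\prod_iP_i$ is a supermartingale. It starts at a value of at most $\rho^t$ and ends at the conditional probability of $\bigcap_i\mathcal E_i$.
\end{proof}

\paragraph*{Existing Work on Lifting}
Alice and Bob \emph{share} a bit if they hold $\phi,\psi\in\{0,1\}^b$ respectively and the bit equals $\sum_i\phi_i\psi_i \bmod 2$. They share a string if they share each of its bits. The following is the randomized, round-preserving lifting theorem of \cite{CFKMP}, specialized to the inner product.

\begin{theorem}[\cite{CFKMP}]\label{thm:lifting}
There is $b=\Theta(\log M)$ with the following property. For every public-coin protocol with $R$ messages and $C\le 2bM$ bits of communication on a shared string $\sigma\in\{0,1\}^M$, there is a randomized $R$-round algorithm that makes $O(C/b+1)$ queries to $\sigma$ in total, and whose output is within statistical distance $o(1)$ of the protocol's output on a uniformly random sharing of $\sigma$.
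\end{theorem}

\paragraph*{Switch graphs}
A \emph{switch graph} is a layered directed graph with sources in its first layer and sinks in its last. Some of its edges are fixed, and the rest are grouped into \emph{chains}. A chain consists of one ordered pair of vertices in each of $\lceil12\log n\rceil+1$ consecutive layers. Consecutive pairs are joined by a \emph{switch}, meaning two edges that are either parallel or crossed. Chains may share vertices, but no possible edge belongs to two switches or is also fixed.

Each chain is labeled by one input bit of Alice or of Bob, who \emph{owns} the chain. A setting of the switches is \emph{valid} if, in every chain, the number of crossed switches has the parity of the label.

\begin{lemma}\label{lem:reduction}
Consider a switch graph with at most $n/2$ vertices, $Y$ sources and $Y$ sinks, where $Y\ge\eps n/2$. A $p$-pass algorithm as in Theorem~\ref{thm:main} yields a public-coin protocol with $2p$ messages of at most $ns$ bits each. With probability $2/3-o(1)$, the protocol accepts if every valid setting has $Y$ vertex-disjoint source--sink paths, and rejects if no valid setting has a source--sink path.
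\end{lemma}
\begin{proof}
Delete the vertices of the first and last layers that are not sources or sinks. Give each source a left copy and each sink a right copy. Give every other vertex both copies, joined by an \emph{identity edge}. Replace each edge $(v,w)$ by an edge from the left copy of $v$ to the right copy of $w$. Add isolated edges to reach $n$ vertices.

If there are $Y$ disjoint paths, this bipartite graph has a perfect matching. If there is no source--sink path, then the identity edges and isolated edges form a matching with no augmenting path, and its size is $n/2-Y$.

Identify each edge of a switch by its switch and its tail, so that edges have names independent of the setting. The players publicly give every edge an independent uniform time in $[0,1]$. Alice streams the edges with time below $1/2$, and Bob streams the rest.

Call a switch \emph{private} if both of its edges are streamed by its owner. This has probability $1/4$, and there are at most $n^2$ chains, so with probability $1-o(1)$ every chain has a private switch. In each chain, all switches except the first private one are set by public coins. The owner sets the remaining switch to get the right parity.

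Each player now knows all the edges that he or she streams. Given the times, the setting is uniform among valid settings. So, up to the failure probability $o(1)$, the order is uniformly random and independent of the graph. The players run the algorithm by exchanging its memory, and Bob announces its answer.
\end{proof}

\section{The Query Problem}\label{sec:query}

Fix $\eta\in(0,1/2)$ and positive integers $K,V,W,d,e,R$ with $V\le W$. Let
\[
J=[V]^d,\qquad X=\Z_W^d,\qquad \Gamma=\Z_W^{2d},\qquad m=2^e .
\]
We regard $J\times X$ as a subset of the group $\Gamma$. Throughout this section we assume that $3$ divides $K$ and that
\begin{equation}\label{eq:assume}
K\ge9/\eta,\qquad |J|\ge|X|^{1-\eta},\qquad 3\cdot2^K\le|X|\le n,\qquad m\le n .
\end{equation}

A \emph{shuffle} is a random permutation of $\{0,1\}^e$ made of $R$ blocks of $e$ steps each. Every step has $m/2$ independent uniform bits of its own. Step $i$ of a block uses the coordinates other than $i$ to select one of these bits, and flips coordinate $i$ if that bit is $1$.

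\begin{definition}[Instances]\label{def:instance}
An \emph{instance} of height $h$ and value $\gamma\in\Gamma$ is sampled as follows.
\begin{itemize}
\item For $h=0$, sample $\lceil\log n\rceil$ independent shuffles $\pi_r$. Then sample tables $f_r:\{0,1\}^e\to\Gamma$ uniformly subject to
\[
\textstyle\sum_r f_r(\pi_r(\xi))=\gamma\quad\text{for all }\xi\in\{0,1\}^e .
\]
The variables are the bits of the shuffles and the entries of the tables.
\item For $h\ge1$, sample $K$ independent uniform \emph{keys} $(j_r,o_r)\in J\times X$. Then sample $K$ tables $f_r:J\times X\to\Gamma$ uniformly subject to
\[
\textstyle\sum_r f_r(j_r,y+o_r)=\gamma\quad\text{for all }y\in X .
\]
Finally sample independent \emph{children} of height $h-1$: for each $r$ a \emph{gate} of value $(j_r,o_r)$, and for each $(r,j,y)$ an \emph{entry} of value $f_r(j,y)$. The variables are those of the children.
\end{itemize}
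The \emph{unplanted} instance is sampled in the same way, except that its own tables $f_r$ are uniform with no constraint.
\end{definition}

Call the entries appearing in one constraint a \emph{tuple}. Different tuples are disjoint. Given a set of queried variables, an instance of height $0$ is \emph{open} if all entries of some tuple have been queried. An instance of greater height is open if all entries of some tuple are open. Otherwise the instance is \emph{closed}. The same definition applies to unplanted instances.

\begin{lemma}\label{lem:closed}
Fix a set $S$ of variables and an assignment to them. The probability that an instance agrees with the assignment and is closed with respect to $S$ does not depend on its value $\gamma$, and is the same for the unplanted instance.
\end{lemma}
\begin{proof}
A set of entries that contains no full tuple has independent uniform values, whether or not the instance is planted. For $h=0$, the lemma follows by conditioning on the shuffles.

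For $h\ge1$, condition on the keys and sum over the set $O$ of open entries, which contains no full tuple. Given the tables, each term is a product of one factor per child. By induction, the factor of an entry outside $O$ does not depend on its value. So each term depends on the tables only through their values on $O$, and these are independent and uniform.
\end{proof}

The view of a deterministic algorithm determines the queried set. So the lemma also applies to the event that the algorithm has a given view and the instance is closed.

We now define our measure of work. Let
\[
\lambda=1-\eta/2,\qquad \tau=|X|^{2-2\eta},\qquad \rho=|X|^{-\eta},
\]
and define $\alpha\in(0,1)$ by $\tau^{-\alpha}=\lambda$. If an algorithm makes $q_t$ queries to an instance in round $t$, its \emph{work} on that instance is $\sum_tq_t^\alpha$. An instance of height $h$ is \emph{opened cheaply} if it is open at the end of some round at which the work on it so far is less than
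\[
\Theta_h=(m/8)^\alpha(2-\lambda)^h .
\]

\begin{lemma}\label{lem:cheap}
For every $h$ and $\gamma$, an $R$-round algorithm opens an instance of height $h$ and value $\gamma$ cheaply with probability at most $\rho$.
\end{lemma}
\begin{proof}
We may assume that the algorithm is deterministic, and that it halts instead of making a round that would bring its work to $\Theta_h$ or more. We must then bound the probability that the instance is open at the end. By Lemma~\ref{lem:closed}, we may compute this probability for the unplanted instance. We use induction on $h$.

\medskip\noindent\emph{Height zero.}
Since $\sum_tq_t^\alpha\ge(\sum_tq_t)^\alpha$, there are at most $m/8$ queries. Fix $\xi$ and $r$, and consider any $R$-round algorithm that makes at most $m/8$ queries to $(\pi_r,f_r)$. Say that it \emph{jumps} in round $t$ if it queries $f_r(\pi_r(\xi))$, or a bit used by the trajectory of $\xi$ in a block after block $t$.

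Condition on the view before round $t$ and on all bits of the blocks before block $t$. If there has been no jump, the trajectory in blocks $t,\dots,R$ uses only unqueried bits. Each such trajectory has conditional probability $2^{-e(R-t+1)}$, which is its probability under uniformly random flips. Under such flips the position is uniform from the end of block $t$ onward, so any given later variable is used with probability at most $2/m$. Hence the first jump occurs in round $t$ with probability at most $2\,\mathbb E[q_t]/m$. Summing over $t$, the entry $f_r(\pi_r(\xi))$ is queried with probability at most $1/4$.

The pairs $(\pi_r,f_r)$ are independent. Apply Lemma~\ref{lem:product} to the events that $f_r(\pi_r(\xi))$ is queried and the pair receives at most $m/8$ queries. A union bound over $\xi$ shows that the instance is open with probability at most $m4^{-\lceil\log n\rceil}\le1/n\le\rho$.

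\medskip\noindent\emph{Greater height.}
Call a round \emph{early} if the total work at its end is less than $\Theta_{h-1}$. Let \emph{Phase~I} consist of the early rounds and the next round, if there is one. The view in the early rounds determines all queries of Phase~I. Let $w$ be the total work in Phase~I. Call an entry \emph{heavy} if the work on it in Phase~I exceeds $\lambda w$, and \emph{light} otherwise.

There are at most $\tau$ heavy entries. Indeed, suppose an entry receives a fraction $\beta_t$ of the $q_t$ queries of round $t$. By concavity, the work on it in Phase~I is
\[
\sum_tq_t^\alpha\beta_t^\alpha\le w\Big(\sum_t\frac{q_t^\alpha}{w}\beta_t\Big)^\alpha .
\]
For a heavy entry the sum in parentheses exceeds $\lambda^{1/\alpha}=1/\tau$. Over all entries, these sums add up to at most $1$.

The work on a light entry over the whole execution is less than $\Theta_{h-1}$. This is clear if all rounds are early. Otherwise $w\ge\Theta_{h-1}$, and the work on the entry is less than
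\[
\lambda w+(\Theta_h-w)\le\Theta_h-(1-\lambda)\Theta_{h-1}=\Theta_{h-1}.
\]

Suppose now that the tuple of some $y\in X$ is open at the end. Then each index $r$ has one of the following types:
\begin{enumerate}
\item[(a)] gate $r$ is open at the end of the early rounds;
\item[(b)] gate $r$ is closed at that time, and the entry $(r,j_r,y+o_r)$ is heavy;
\item[(c)] the entry $(r,j_r,y+o_r)$ is light and is open at the end.
\end{enumerate}
Some type therefore holds for all indices in a set $I$ of size $K/3$. Fix $y$, $I$ and the type.

In types (a) and (c), there are $K/3$ children that are opened cheaply. Conditioned on the keys and tables, these are specified independent instances. By induction and Lemma~\ref{lem:product}, the probability is at most $\rho^{K/3}$.

For type (b), condition on the view in the early rounds and on the gates in $I$ being closed at that time. This fixes the heavy entries. The tables are independent of the keys, so by Lemma~\ref{lem:closed} the keys indexed by $I$ are still independent and uniform. The probability is thus at most $(\tau/(|J||X|))^{K/3}\le\rho^{K/3}$.

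By a union bound and \eqref{eq:assume}, the instance is open with probability at most
\[
3\cdot2^K|X|\rho^{K/3}\le3\cdot2^K|X|^{-2}\le\rho .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:query}
Let $R\le(1+\eta^2/8)^k$ with $k\ge1$. Consider a randomized $R$-round algorithm that makes at most $Q=(m/8)|X|^{2(1-\eta)^2k}$ queries to an instance of height $k$. Its acceptance probabilities for any two values differ by at most $\rho$.
\end{lemma}
\begin{proof}
The work is at most $RQ^\alpha=R(m/8)^\alpha\lambda^{-(1-\eta)k}$. This is less than $\Theta_k$, because
\[
(2-\lambda)\lambda^{1-\eta}=(1-\eta^2/4)(1-\eta/2)^{-\eta}\ge(1-\eta^2/4)(1+\eta^2/2)>1+\eta^2/8 .
\]
Fix the algorithm's coins. By Lemma~\ref{lem:cheap}, the instance ends open with probability at most $\rho$. By Lemma~\ref{lem:closed}, the probability of accepting with the instance closed does not depend on the value.
\end{proof}

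\section{The Lower Bound}

\subsection{Parameters and the Main Lemma}

\begin{definition}[Parameters]\label{def:parameters}
Given $\delta,n,\eps,s$, let $\eta=\delta/24$ and $K=3\lceil3/\eta\rceil$. Set
\begin{gather*}
z=\Big\lceil\frac{1200KL}{\eta}\Big\rceil,\qquad
k=\Big\lfloor\frac{\eta\log(1/\eps)}{11K\log z}\Big\rfloor,\qquad
\Lambda=z^{11Kk},\qquad R=\lfloor(1+\eta^2/8)^k\rfloor,\\
V=z^K,\qquad W=(z^7-z^6)V,\qquad B_k=R\lceil\log n\rceil^5,\qquad G=W^kB_k .
\end{gather*}
Let $d$ be the least integer such that $U=G^d$ satisfies $U^{1-6\eta}\ge\Lambda^3s$. Let $m=2^e$ be the largest power of two with $\Lambda mU\le n/2$.
\end{definition}

We record some consequences. Take $\kappa\le\eta/(440K)$. Since $z=O(\log n)$, we have $k\ge1$, and hence
\[
\eps^{-\eta/2}\le\Lambda\le\eps^{-\eta}\le n^\eta .
\]
It follows that $z^k\ge\log^{20}n$. Since $R\le2^k\le z^{k/2}$, we get
\begin{equation}\label{eq:sizes}
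z^2B_k\le z^k,\qquad \Lambda^{1/11}\le G\le\Lambda,\qquad W^k\ge G^{1-\eta}.
\end{equation}
The minimality of $d$ gives $d\le1+\frac{44}{3}(3+\log s/\log\Lambda)\le30L/\eta$, so
\begin{equation}\label{eq:z}
z\ge40Kd .
\end{equation}
Minimality also gives $U\le\Lambda^5n^{1-3\delta/4}$. Thus $\Lambda U\le n^{1-\delta/2}$ and $m\ge2$. Finally, $z^K\le W\le z^{K+7}$, so the assumptions \eqref{eq:assume} hold and $\rho\le z^{-9}$.

Write the variables of an instance of height $k$ in binary, using $\lceil\log W\rceil$ bits for each coordinate of a table entry. This takes at most $n^4$ bits, and we pad to exactly $n^4$. Alice and Bob share these bits with $b=\Theta(\log n)$ as in Theorem~\ref{thm:lifting}.

\begin{lemma}\label{lem:graph}
There is a switch graph with at most $\Lambda mU$ vertices, $mU$ sources and $mU$ sinks, with the following property. Suppose the players share an instance of height $k$ and value $\gamma$, and consider any valid setting.
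\begin{enumerate}
\item If $\gamma=0$, there are $mU$ vertex-disjoint source--sink paths.
\item If $\gamma=(1,0,\dots,0)$, there is no source--sink path.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose the algorithm makes $p$ passes, where $2p\le R$. We have $mU>n/(4\Lambda)\ge\eps n/2$. So Lemmas~\ref{lem:graph} and~\ref{lem:reduction} give a protocol that tells the two values apart with probability $2/3-o(1)$. Theorem~\ref{thm:lifting} turns it into an $R$-round query algorithm whose acceptance probabilities for the two values differ by at least $1/3-o(1)>\rho$. Its number of queries is
\[
O(Rns)=O(R\Lambda mUs)\le\frac m8U\Lambda^3s\le\frac m8U^{2-6\eta}\le\frac m8|X|^{2(1-\eta)^2k},
\]
where the last step uses $|X|^k=W^{dk}\ge U^{1-\eta}$. This contradicts Lemma~\ref{lem:query}.

Hence $2p\ge(1+\eta^2/8)^k$. Since $\log z=O(\log L)$, we have $k=\Omega(\log(1/\eps)/\log L)$, and the theorem follows for small enough $\kappa$.
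\end{proof}

\subsection{Description of the Graph}

We describe the graph as a program. A \emph{step} of the program is the set of edges between two consecutive layers. A vertex is a layer together with the contents of some registers. Each step has a positive integer \emph{duration}, and the \emph{time} of a layer is the total duration of the steps before it.

The program is a tree of nested \emph{calls} of depths $0,\dots,k$. A call of depth $i$ evaluates an instance of height $k-i$. Its \emph{own} steps are those that lie in none of its subcalls.

\paragraph*{Scales}
For $0\le i\le k$ define
\[
T_i=z^{6(k-i)+2}B_k,\qquad \theta_i=(zV)^{k-i},\qquad B_i=T_i\theta_i/z^2 .
\]
These are the scales of time, direction and position at depth $i$. Let $B_{k+1}=1$. Note that $B_{i-1}/B_i=z^7V$ for $1\le i\le k$. The units in which we measure deviations are
\[
u_i=T_i\theta_i^2/z^2\quad(i<k),\qquad u_k=1/z .
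\]

\paragraph*{Registers}
A vertex holds the following:
\begin{itemize}
\item a \emph{position} $x\in[B_0]^d$, an \emph{energy} $E$ modulo $zu_0$, and a string $\xi\in\{0,1\}^e$;
\item \emph{data registers} $D_0,\dots,D_k\in\Z_W^2$;
\item for each $1\le i\le k$, two \emph{locks} $g_i,h_i$, which are integers modulo $H_i=zu_{i-1}/u_i$;
\item three scratch bits.
\end{itemize}
The \emph{index} of $D_i$, $g_i$ and $h_i$ is $i$. The scratch bits have index $k+1$.

\paragraph*{Addresses}
Consider a call of depth $i$. Let $t_\ell$ be the starting time of the call of depth $\ell$ that contains it, for $1\le\ell\le i$. A \emph{prefix} is a sequence $\mathbf j=(j_1,\dots,j_i)\in J^i$. Its \emph{direction} is $a(\mathbf j)=\sum_{\ell\le i}\theta_\ell j_\ell$. Distinct prefixes in $J^i$ have distinct directions in $\theta_i\Z^d$.

Let $W'=W+z^2V$. A sequence of \emph{digits} $\mathbf y=(y_1,\dots,y_{k+1})$ is \emph{$i$-proper} if
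\[
y_\ell\in[W']^d\ \text{ for }\ell\le\min(i+1,k),\qquad
y_\ell\in[W]^d\ \text{ for }i+1<\ell\le k,\qquad
y_{k+1}\in[B_k]^d .
\]
A vertex at time $t$ in the call has \emph{address} $(\mathbf j,\mathbf y)$ if $\mathbf y$ is $i$-proper and its position is
\[
\pos(\mathbf j,\mathbf y,t)=\sum_{\ell=1}^{k+1}B_\ell y_\ell+\sum_{\ell=1}^{i}(t-t_\ell)\theta_\ell j_\ell .
\]
This point lies in $[B_0]^d$, because $W'+z^2V\le z^7V$. For a given prefix, the position determines the digits. A vertex may have addresses with many different prefixes.

At the start of a subcall, the addresses $(\mathbf j,\mathbf y)$ and $((\mathbf j,j),\mathbf y)$ give the same position for every $j\in J$. At the end of the subcall, $((\mathbf j,j),\mathbf y)$ gives the same position as $(\mathbf j,\mathbf y)$ with $y_{i+1}$ replaced by $y_{i+1}+z^2j$.

Each subcall is tagged either ``gate $r$'' or ``table $r$''. A call and an address then \emph{select} an instance of height $k-i$, as follows. Start from the shared instance. For $\ell=1,\dots,i$, move to gate $r$ if the call of depth $\ell$ is tagged ``gate $r$'', and to the entry $(r,j_\ell,y_\ell\bmod W)$ if it is tagged ``table $r$''.

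\paragraph*{Edges}
Each own step of a call of depth $i$ is given by an instruction. Let the step run from time $t$ to time $t+\Delta$. Take any prefix $\mathbf j\in J^i$ and any vertex at time $t$ that has an address $(\mathbf j,\mathbf y)$ and whose registers of index above $i+1$ are zero. The instruction specifies new digits $\mathbf y'$ and new register contents; whatever it does not mention stays the same. We add an edge, said to \emph{have prefix} $\mathbf j$, to the resulting vertex at position $\pos(\mathbf j,\mathbf y',t+\Delta)$. If the instruction contains a test that fails, we add no edge.

The \emph{velocity} $v$ of an edge is its change in position divided by $\Delta$. Every edge adds $\Delta|v|^2$ to the energy.

\paragraph*{Locks}
In a call of depth $i<k$, define for a direction $a$ and a vertex at time $t$
\begin{equation}\label{eq:potential}
F_a=\Big\lfloor\frac{E}{u_{i+1}}\Big\rfloor+\sum_{c=1}^d\Big\lfloor\frac{ta_c^2-2a_cx_c}{u_{i+1}}\Big\rfloor \pmod{H_{i+1}} .
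\end{equation}
This is well defined, since $u_{i+1}H_{i+1}=zu_i$ divides $zu_0$. We call its summands the \emph{energy term} and the \emph{coordinate terms}. To \emph{test} a lock is to check that it is congruent to an integer in $[-d,5d]$, and then to reset it to zero.

\paragraph*{Calls of depth less than $k$}
The procedure $\Call_i(c,\pm,D)$ has a coordinate $1\le c\le d$, a sign, and a data register $D$ of index at most $i$. It is meant to add $\pm(\gamma_c,\gamma_{d+c})$ to $D$, where $\gamma$ is the value of the selected instance. In the instructions below, $(\mathbf j,\mathbf y)$ is the address used by the edge and $a=a(\mathbf j)$.

For $i<k$ the call has $K$ stages. Stage $r$ uses the following subroutine to read one coordinate of the $r$-th key.

\begin{quote}
$\Load(c',\pm)$: In one own step, subtract from $g_{i+1}$ the value of $F_a$ at the head of the edge. Run $\Call_{i+1}(c',\pm,D_{i+1})$, tagged ``gate $r$''. In one own step, add to $g_{i+1}$ the value of $F_a$ at the tail of the edge, and test $g_{i+1}$.
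\end{quote}

Stage $r$ is as follows. Here $t^-$ and $t^+$ are the times at which the subcall in line 2 starts and ends. In lines 1 and 3, $(j,o)\in[W]^2$ denotes the content of $D_{i+1}$, and $a'_{c'}=a_{c'}+\theta_{i+1}j$.

\begin{enumerate}
\item For $c'=1,\dots,d$: run $\Load(c',+)$, then one own step, then $\Load(c',-)$. The own step adds $o$ modulo $W$ to coordinate $c'$ of $y_{i+1}$. Using the new digits, it then subtracts from $h_{i+1}$ the coordinate term $c'$ of $F_{a'}$ for time $t^-$ and position $\pos(\mathbf j,\mathbf y,t^-)$.
\item In one own step, subtract from $h_{i+1}$ the energy term at the head of the edge. Run $\Call_{i+1}(c,\pm,D)$, tagged ``table $r$''. In one own step, add to $h_{i+1}$ the energy term at the tail of the edge.
\item For $c'=1,\dots,d$: run $\Load(c',+)$, then one own step, then $\Load(c',-)$. The own step adds to $h_{i+1}$ the coordinate term $c'$ of $F_{a'}$ for time $t^+$ and position $\pos(\mathbf j,\mathbf y,t^+)$. It then subtracts $z^2j+o$ from coordinate $c'$ of $y_{i+1}$ and reduces the result modulo $W$.
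\item In one own step, test $h_{i+1}$.
\end{enumerate}

Each subcall has duration $T_{i+1}$, and we give each own step duration $T_i/z$. There are at most $18Kd<z$ own steps and subcalls in total. We lengthen the last own step so that the call has duration exactly $T_i$.

\paragraph*{Calls of depth $k$}
These calls consist of steps of duration $1$ that leave the digits unchanged. For each pair $(\pi_r,f_r)$ of the selected instance, the call applies $\pi_r$ to $\xi$. It then adds coordinates $c$ and $d+c$ of $\pm f_r(\xi)$ to $D$, one binary digit at a time, and applies $\pi_r^{-1}$. This is a sequence of $O(R\log^2n)$ operations of the form ``if a shared bit is $1$, apply a fixed permutation to the registers''. The shared bit is determined by the address and $\xi$, and the operation does not change which bit that is.

To carry out such an operation, let the players hold $\phi$ and $\psi$ for this bit. For each $\ell\le b$, flip the first scratch bit if $\phi_\ell=1$ and the second if $\psi_\ell=1$, add their product to the third modulo $2$, and repeat the two flips. The third scratch bit now equals the shared bit. Apply the permutation if it is $1$, and then repeat the computation to clear it.

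Only the conditional flips depend on the input. Each occupies $\lceil12\log n\rceil$ steps. For every address and every content of the other registers, we implement it by a chain on the two values of the flipped bit, labeled by $\phi_\ell$ or $\psi_\ell$. Edges with different prefixes have different velocities, so different chains share no possible edge. The call has $O(R\log^4n)$ steps, and we pad it with idle steps to duration $T_k$.

\paragraph*{Sources and sinks}
The whole program is $\Call_0(1,+,D_0)$. A source is a vertex at time $0$ with digits $y_1,\dots,y_k\in[W]^d$ and $y_{k+1}\in[B_k]^d$, with any $\xi$, and with all other registers zero. There are $mU$ sources. In one extra layer we put a sink for the pair $(x,\xi)$ of each source. It receives an edge from every vertex at time $T_0$ that has this pair and has $D_0=0$.

\subsection{Analysis}

For a path $P$ and a direction $a$, define the \emph{deviation}
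\[
\dev_a(P)=\sum_{\text{edges of }P}\Delta\,|v-a|^2 ,
\]
where $\Delta$ and $v$ are the duration and velocity of the edge. The first claim says that deviation detects wrong prefixes. The second says that a lock turns a bound on the deviation at one scale into a bound at the next.

\begin{claim}\label{clm:deviation}
Let $P$ be a path through a call of depth $i$, let $\mathbf j\in J^i$, and let $a=a(\mathbf j)$.
\begin{enumerate}
\item If the prefix of every edge of $P$ begins with $\mathbf j$, then $\dev_a(P)\le4du_i$.
\item If $\dev_a(P)\le8du_i$, then $P$ uses an edge with prefix $\mathbf j$ in every own step of the call.
\end{enumerate}
\end{claim}
\begin{proof}
At depth $k$, the velocity of an edge equals the direction of its prefix. So for $i=k$, an edge contributes $0$ if it has prefix $\mathbf j$, and at least $1>8du_k$ otherwise.

Let $i<k$. An own step at depth $\ell<k$ changes only the digit $y_{\ell+1}$, and this moves each coordinate of the position by less than $B_\ell$. Its duration is at least $T_\ell/z$. So in each coordinate its velocity is within $zB_\ell/T_\ell=\theta_\ell/z$ of the direction of its prefix.

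The direction of a prefix that begins with $\mathbf j$ is within $V\theta_{i+1}=\theta_i/z$ of $a$ in each coordinate. In part 1 we therefore get $\dev_a(P)\le T_id(2\theta_i/z)^2=4du_i$.

For part 2, an edge in an own step with a different prefix has $|v-a|\ge\theta_i/2$. It contributes at least $(T_i/z)\theta_i^2/4=zu_i/4$, which exceeds $8du_i$ by \eqref{eq:z}.
\end{proof}

\begin{claim}\label{clm:lock}
Let $P$ be a path through a call of depth $i+1$. Let $a=a(\mathbf j)$ with $\mathbf j\in J^i$, and let $a'=a+\theta_{i+1}j$ with $j\in J$. Suppose a lock of index $i+1$ holds the value of $F_{a'}$ at the end of $P$ minus its value at the start.
\begin{enumerate}
\item If $\dev_{a'}(P)\le4du_{i+1}$, then the test passes.
\item If $\dev_a(P)\le8du_i$ and the test passes, then $\dev_{a'}(P)\le8du_{i+1}$.
\end{enumerate}
\end{claim}
\begin{proof}
Track the energy along $P$ as a real number. Along an edge, $E+t|a'|^2-2\langle a',x\rangle$ increases by exactly $\Delta|v-a'|^2$. There are $d+1$ rounded terms in \eqref{eq:potential}. So the lock is congruent to an integer $N$ with
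\[
\big|N-\dev_{a'}(P)/u_{i+1}\big|<d+1 .
\]
In particular $N\ge-d$, and part 1 follows.

For part 2, we have
\[
\dev_{a'}(P)\le2\,\dev_a(P)+2T_{i+1}|a'-a|^2\le16du_i+2dT_{i+1}\theta_i^2/z^2\le18du_i .
\]
So $N$ is within $21du_i/u_{i+1}<H_{i+1}$ of every integer in $[-d,5d]$. If the test passes, $N$ itself lies in this interval. Hence $\dev_{a'}(P)<(6d+1)u_{i+1}$.
\end{proof}

\begin{lemma}\label{lem:call}
Fix a valid setting and an occurrence of $\Call_i(c,\pm,D)$. Take a vertex at its start that has address $(\mathbf j,\mathbf y)$ with $y_{i+1},\dots,y_k\in[W]^d$, and whose registers of index above $i$ are zero. Let $a=a(\mathbf j)$, and let $\gamma$ be the value of the selected instance.

Then exactly one path $P$ from this vertex through the call has $\dev_a(P)\le8du_i$. The prefixes of its edges all begin with $\mathbf j$. It ends at address $(\mathbf j,\mathbf y)$ with $\pm(\gamma_c,\gamma_{d+c})$ added to $D$, and with no other change apart from position and energy.
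\end{lemma}
\begin{proof}
We use downward induction on $i$. For $i=k$, Claim~\ref{clm:deviation} shows that the path in question is the one that uses prefix $\mathbf j$ throughout. It stays in each chain that it enters, so it performs the intended operations. These add the two chosen coordinates of $\pm\sum_rf_r(\pi_r(\xi))=\pm\gamma$ to $D$.

Let $i<k$, and let $P$ be any path from the given vertex with $\dev_a(P)\le8du_i$. The same bound holds for each part of $P$. By Claim~\ref{clm:deviation}, $P$ has prefix $\mathbf j$ in all own steps. So before and after every subcall it has an address with prefix $\mathbf j$, and its registers of index above $i+1$ are zero. Note also that no edge of a subcall changes a register of index at most $i+1$, other than the data register given to that subcall.

\medskip\noindent\emph{Loads are correct.}
In every $\Load$, the path passes the test of $g_{i+1}$. Claim~\ref{clm:lock} with $j=0$ bounds its deviation in the subcall by $8du_{i+1}$. So the induction hypothesis applies with prefix $(\mathbf j,0)$. The $\Load$ therefore leaves the digits unchanged, and adds to $D_{i+1}$ the intended coordinates of the selected gate, with the intended sign.

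\medskip\noindent\emph{The path stays in its instance.}
Consider stage $r$, and suppose it starts with digits $\mathbf y$ and with the registers of index $i+1$ zero. Let $(j^*,o^*)$ be the $r$-th key of the selected instance, and let $a'=a+\theta_{i+1}j^*$. Since the loads are correct, line 1 replaces $y_{i+1}$ by $y_{i+1}+o^*\bmod W$. When the table subcall starts, $h_{i+1}$ holds minus the current value of $F_{a'}$.

Let $P'$ be the part of $P$ in the table subcall. Let $\mathbf y^-$ and $\mathbf y^+$ be the digits at its two ends, with respect to $\mathbf j$. By Cauchy--Schwarz,
\begin{equation}\label{eq:drift}
\Big|\sum_\ell B_\ell(y_\ell^+-y_\ell^-)\Big|
=\Big|\sum_{\text{edges of }P'}\Delta(v-a)\Big|
\le\sqrt{T_{i+1}\cdot8du_i}
=\sqrt{8d}\,z^5VB_{i+1}.
\end{equation}
Both digit sequences are $i$-proper. So in each of them, the digits with $\ell>i$ contribute a number in $[0,W'B_{i+1})$ to each coordinate. If the digits with $\ell\le i$ were not all equal, their contributions would differ in some coordinate by a nonzero multiple of $B_i$. The left side of \eqref{eq:drift} would then exceed
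\[
B_i-W'B_{i+1}=(z^6-z^2)VB_{i+1},
\]
which is impossible by \eqref{eq:z}. Hence $y_1,\dots,y_i$ are unchanged.

\medskip\noindent\emph{The path reads the right entry.}
The loads in line 3 therefore select the same gate as those in line 1, and return the same key. When coordinate term $c'$ is added to $h_{i+1}$, coordinate $c'$ of the digits is still as in $\mathbf y^+$. So at line 4, the lock $h_{i+1}$ holds the change in $F_{a'}$ along $P'$. The test passes, and Claim~\ref{clm:lock} gives $\dev_{a'}(P')\le8du_{i+1}$.

The induction hypothesis now applies to $P'$ with prefix $(\mathbf j,j^*)$. It shows that $P'$ is uniquely determined and adds the two chosen coordinates of $\pm f_r(j^*,y_{i+1}+o^*)$ to $D$. It also shows that $\mathbf y^+$ is $\mathbf y^-$ with $z^2j^*$ added to digit $i+1$. So line 3 restores the digits $\mathbf y$, and the stage ends with the registers of index $i+1$ zero.

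Summing over the $K$ stages, Definition~\ref{def:instance} shows that $D$ changes by $\pm(\gamma_c,\gamma_{d+c})$. Every edge of $P$ was forced, so there is at most one such path.

\medskip\noindent\emph{Existence.}
Use prefix $\mathbf j$ in the own steps. In the subcalls, use the paths given by induction for the prefixes $(\mathbf j,0)$ and $(\mathbf j,j^*)$. The digits stay $i$-proper, because $W'=W+z^2V$. Every test passes by part 1 of Claims~\ref{clm:deviation} and~\ref{clm:lock}. The resulting path has deviation at most $4du_i$ by Claim~\ref{clm:deviation}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:graph}]
At depth $0$ the prefix is empty, so by Claim~\ref{clm:deviation} every path through the program has deviation at most $4du_0$ from the zero direction. By Lemma~\ref{lem:call}, each source has exactly one path to time $T_0$. This path ends with the source's own pair $(x,\xi)$ and with $D_0=(\gamma_1,\gamma_{d+1})$.

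The paths of two sources cannot meet. Otherwise we could switch from one to the other and get a second path from the same source. So if $\gamma=0$, the sources reach distinct sinks along disjoint paths. If $\gamma_1=1$, no source reaches a sink.

It remains to count the vertices. By \eqref{eq:sizes}, $T_0\le z^{7k}$ and $u_0\le z^{(2K+9)k}$.
\begin{itemize}
\item There are at most $z^{8k}$ layers.
\item The pair $(x,\xi)$ takes $mB_0^d=(z/(z-1))^{dk}mU\le2^kmU$ values. Together with the scratch bits, this gives at most $z^kmU$ values.
\item Every duration is $1$, $z^5T_{i+1}$ or $\nu T_{i+1}$ for some $i<k$, where $\nu\le z^6$ is an integer independent of $i$. So the energy is a multiple of $1/(z^5\nu T_1)$, and it takes at most $z^{12}T_1u_0\le z^{(2K+28)k}$ values.
\item The data registers take $W^{2(k+1)}\le z^{(4K+28)k}$ values.
\item The moduli of the locks telescope, so the locks take $(z^ku_0/u_k)^2\le z^{(4K+22)k}$ values.
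\end{itemize}
The total is at most $z^{(10K+87)k}mU$. Since $K\ge216$, this is at most $\Lambda mU$.
\end{proof}

\section{Open Problems}

For $\eps\le1/\polylog(n)$ and subquadratic space $n\cdot\poly(1/\eps)$, the number of passes needed to approximate the matching size is polynomial in $1/\eps$, in either arrival order. What is the exponent? Is it smaller for random order than for adversarial order, or smaller for estimating the size than for finding the edges?

With $n^{2-\delta}$ space our exponent loses the factor $\log L$, because each level of the construction costs a polynomial in the dimension $d$. Can this loss be removed?

Finally, one random-order pass suffices for constant $\eps$, while polynomially many are needed for $\eps\le1/\polylog(n)$. It would be interesting to know where the transition takes place.

\end{document}
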